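\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem*{lemma*}{Lemma}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newenvironment{demo}[1]{\par\smallskip\noindent{\bf #1.}}{\par\smallskip}
\numberwithin{equation}{subsection}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\p{\partial}
\def\dd{\mathbf{d}}
\DeclareMathOperator{\dist}{dist}

\title[Unique continuation with triple characteristics]
{Regularity of roots and unique continuation for planar elliptic operators with triple characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an elliptic operator of order $m$ in two variables with smooth complex coefficients has the weak unique continuation property if its characteristic roots have multiplicity at most three. Nothing is assumed about the way in which the roots meet. By a classical example of Pli\'s, three cannot be replaced by four. It is enough that the leading coefficients are $C^{3,1}$, those of order $m-1$ Lipschitz, and the others bounded. For roots of multiplicity at most $n$, with $n$ arbitrary, we obtain the same conclusion if the lower order terms have order at most $m-n/2$. In particular, it holds for all homogeneous elliptic operators with smooth coefficients in the plane. The proof rests on a two-dimensional form of the absolute continuity of the roots of polynomials: their gradients are dominated by the Hessian of a $C^1$ function, which serves as a Carleman weight.
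\end{abstract}

\maketitle

\section{Introduction}

Consider a differential operator
\[
P=P_m+P_{m-1}+\cdots+P_0,\qquad P_j=\sum_{|\alpha|=j}a_\alpha(x)\p^\alpha,
\]
with complex coefficients on a connected open set $\Omega\subseteq\R^2$, and put $p_j(x;z)=\sum_{|\alpha|=j}a_\alpha(x)z^{\alpha_1}$. The operator is elliptic if $p_m(x;\cdot)$ has degree $m$ and no real root. The roots of $p_m(x;\cdot)$ are called the characteristic roots. One says that $P$ has the (weak) unique continuation property if a solution of $Pu=0$ which vanishes on a nonempty open set vanishes identically. For $C^\infty$ coefficients this may fail, and the problem is to determine which multiplicities of the characteristic roots guarantee it.

The case of simple roots goes back to Carleman \cite{Carleman}. Double roots which depend regularly on $x$ are covered by the theory of Calder\'on and H\"ormander, see \cite[Chapter 28]{Hormander}. Watanabe \cite{Watanabe71} proved unique continuation for a class of operators with triple roots, which contains all operators with principal part $\Delta^3$ and Lipschitz lower order coefficients. Watanabe and Zuily \cite{WZ} allowed smooth roots of variable multiplicity. For higher multiplicity $n$ there are theorems of Protter \cite{Protter} and Goorjian \cite{Goorjian} for special principal parts, in which the lower order terms have order at most $m-n/2$. On the negative side, Pli\'s \cite[Theorem 4]{Plis} constructed a counterexample in the plane with $C^\infty$ coefficients and a fourfold root; see also \cite{Nakane}. Cohen \cite{Cohen} showed that already a triple root permits counterexamples if the coefficients of $P_{m-1}$ are only continuous.

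In general the roots are not even Lipschitz; take $p_3=(z-i)^3-x_1$. Then $P$ cannot be factored into first order operators with regular coefficients. Nonsmooth double roots were treated by Watanabe \cite{Watanabe73} and Zuily \cite{Zuily81} under nondegeneracy conditions, such as finite order of vanishing of the discriminant; see also the discussion in \cite{MRV}. Fujii \cite{Fujii} took up the triple case, about which the example of Pli\'s says nothing, and proved uniqueness for a class of operators in two variables with nonsmooth triple roots. This is the closest earlier result that we know. To our knowledge it has remained undecided whether triple roots in general behave like simple ones or like fourfold ones.

In this paper we settle that question. We show in section \ref{UC} that an elliptic operator in the plane has the unique continuation property in each of the following cases:
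\begin{enumerate}
\item The roots have multiplicity at most $3$, the coefficients of $P_m$ are $C^{3,1}$, those of $P_{m-1}$ are Lipschitz, and the others are bounded.
\item The roots have multiplicity at most $n$, the coefficients of $P_m$ are $C^{n,1}$, and the lower order terms have bounded coefficients and order at most $m-n/2$.
\end{enumerate}
Thus every elliptic operator with smooth coefficients has the property if it is of order at most three, or real and of order at most six, or homogeneous. We also obtain a H\"older estimate for the propagation of smallness.

The starting point is an idea of Rainer \cite{Rainer}. By splitting off clusters of roots, centering them, and rescaling, he showed that the roots of a generic smooth curve of polynomials become smooth after a substitution $t\mapsto\pm t^N$. So their singularities are fractional powers, and their derivatives, though unbounded, are integrable. (The genericity assumption was later removed by Parusi\'nski and Rainer \cite{PR16,PR18}.) A Carleman estimate with weight $e^{\tau\phi}$ requires, roughly, that the Hessian of $\phi$ dominates the gradients of the characteristic roots, while $\nabla\phi$ stays nearly constant. Integrability is what makes these two demands compatible.

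In section \ref{poly} we prove a planar version of the fractional power behavior for polynomial coefficients: the gradients of the roots are bounded by an integrable power of the distance to a semialgebraic curve. In section \ref{major} we pass to differentiable coefficients by Taylor approximation on all dyadic scales, a device familiar from Yomdin's work \cite{Yomdin}. The outcome is a $C^1$ function whose Hessian dominates the gradients of the roots. This is enough for (2).

In case (1) there is a further difficulty. Near a triple root the term $P_{m-1}$ is not negligible, as is known from \cite{Watanabe71,Cohen}, and it must be incorporated in the cubic factor of $p_m$. The modified factor depends on $\nabla\phi$, so the weight has to control roots which depend on the weight itself. We resolve this circularity in section \ref{weight} by a correction on the scale $\tau^{-1/3}$. The Carleman estimate follows in section \ref{Carl}, by H\"ormander's method of freezing coefficients on small discs of slowly varying size.

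Weights adapted to the modulus of continuity of the coefficients appear in \cite{Tarama}. The absolute continuity of radicals was used for hyperbolic equations in \cite{CJS}. For a general account of uniqueness in the Cauchy problem see \cite{Zuily83}.

\section{Preliminaries}

\subsection{Notation}
$B(y,s)$ is the open disc with center $y$ and radius $s$. We write $C,c$ for positive constants, and $a\approx b$ if $cb\le a\le Cb$. Monotonicity is meant in the weak sense. We fix an integer $n\ge1$ and set
\[
\gamma=1-\frac1{2n^2},\qquad\text{so that}\quad \max\Big\{\frac12,1-\frac1n\Big\}\le\gamma<1 .
\]
We also fix a compact set $\Sigma\subseteq\C\setminus\R$. For $\nu\in\Sigma$ let
\[
X_\nu=\p_1-\nu\p_2,\qquad \Delta_\nu=X_\nu X_{\bar\nu}.
\]
The operators $\Delta_\nu$ are real and uniformly elliptic. Inequalities for $\Delta_\nu\psi$ are understood in the sense of distributions and for all $\nu\in\Sigma$.

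\subsection{The distance between two polynomials}\label{dist}
For monic polynomials $F=\prod_{j=1}^N(z-\lambda_j)$ and $G=\prod_{j=1}^N(z-\mu_j)$ and for $\delta>0$ put
\[
\dd(F,G)=\min_{\pi\in \mathrm S_N}\max_j|\lambda_j-\mu_{\pi(j)}|,\qquad
[F]_\delta(z)=\prod_{j=1}^N(|z-\lambda_j|+\delta).
\]

\begin{lemma*}
\begin{enumerate}
\item There are $\nu_1,\dots,\nu_N$ with $|\nu_j-\lambda_j|\le2N\delta$ and $|\nu_i-\nu_j|\ge\delta$ for $i\ne j$.
\item If $\dd(F,G)\le\delta$, then $|G|\le[F]_\delta$ on $\C$.
\item If $|G|\le A[F]_\delta$ on $\C$, then $\dd(F,G)\le C(A,N)\delta$.
\end{enumerate}
\end{lemma*}

\begin{demo}{Proof}
For (1) choose $\nu_j$ successively among the points $\lambda_j+2k\delta$, $0\le k<N$; each earlier choice excludes at most one of them. Statement (2) is clear. For (3) we use Lagrange's formula
\[
G(z)=\prod_i(z-\nu_i)\Big(1+\sum_j\frac{c_j}{z-\nu_j}\Big),\qquad c_j=\frac{G(\nu_j)}{\prod_{i\ne j}(\nu_j-\nu_i)} .
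\]
By hypothesis $|c_j|\le C\delta$. If the $c_j$ are replaced by $sc_j$ with $0\le s\le1$, all roots lie in the union of the discs $|z-\nu_j|\le NC\delta$. As $s$ varies, each root stays in one component of this union.
\qed\end{demo}

Three consequences of (3) will be used. First,
\begin{equation}\label{const}
\dd(F,F+t)\le C|t|^{1/N}\qquad(t\in\C).
\end{equation}
Second, if $N=3$ and $\sum\lambda_j=0$, then $|z|\le\max_j|z-\lambda_j|$, whence
\begin{equation}\label{lin}
\dd(F,F+tz)\le C|t|^{1/2}.
\end{equation}
Third, if the coefficients of $F$ and $G$ are bounded and differ by at most $t$, then
\begin{equation}\label{ostr}
\dd(F,G)\le Ct^{1/N}.
\end{equation}

\subsection{Splitting}\label{split}
If a monic polynomial is a product of monic factors without common roots, then all nearby polynomials have such a factorization, with factors depending analytically on the coefficients \cite[2.4]{Rainer}.

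\subsection{Curves}\label{curves}
By a \emph{curve} we mean a closed semialgebraic subset of $\R^2$ of dimension at most one, possibly empty. A family of curves has \emph{bounded complexity} if its members are defined by formulas of bounded length in polynomials of bounded degree. An \emph{$\varepsilon$-graph} is a set which in some orthonormal coordinates is the graph of an $\varepsilon$-Lipschitz function $\R\to\R$.

For fixed $\varepsilon>0$, a curve $Z$ of bounded complexity is contained in a bounded number of $\varepsilon$-graphs. Indeed, cell decomposition cuts $Z$ into a bounded number of points and $C^1$ arcs along which the tangent turns by less than $\arctan\varepsilon$; cf.\ \cite{Kurdyka}. In particular,
\begin{equation}\label{int}
\int_{B(x,s)}\dist(\xi,Z)^{-\gamma}\,d\xi\le Cs^{2-\gamma}.
\end{equation}

\subsection{First order estimates}\label{first}
For nonreal $\nu$ and $\zeta\in\R^2$ let $\sigma(\nu,\zeta)$ be the complex number $\sigma$ determined by
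\[
(\operatorname{Re}(\sigma\nu),\operatorname{Re}\sigma)=-\zeta .
\]
It depends smoothly on $(\nu,\zeta)$, and $|\sigma(\nu,\zeta)|\approx|\zeta|$ for $\nu\in\Sigma$. Given a real function $\phi$ and $\tau>0$, we write $\|v\|=\|e^{\tau\phi}v\|_{L^2}$.

\begin{lemma*}
Let $B$ be a disc with center $y$, let $\nu\in\Sigma$, and let $\phi\in C^1(B)$ satisfy $\Delta_\nu\phi\ge a>0$ and $|\nabla\phi-\nabla\phi(y)|\le b$ in $B$. Put $\sigma=\tau\sigma(\nu,\nabla\phi(y))$. Then, for $v\in H^1$ with compact support in $B$,
\[
2\tau a\|v\|^2\le\|X_\nu v\|^2,\qquad
\|\nabla v-\sigma v\,(\nu,1)\|\le C(\|X_\nu v\|+\tau b\|v\|).
\]
\end{lemma*}

\begin{demo}{Proof}
For the first estimate we may mollify and assume that $\phi$ and $v$ are smooth. The operator $A=e^{\tau\phi}X_\nu e^{-\tau\phi}$ satisfies $A^*A-AA^*=2\tau\Delta_\nu\phi$, and the estimate follows.

For the second write $\sigma(\nu,1)=i\xi-\tau\nabla\phi(y)$ with $\xi\in\R^2$; here $\sigma(\nu,1)$ is the vector $(\sigma\nu,\sigma)$. Let $V=e^{\tau\phi-i\xi\cdot x}v$. Then
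\[
e^{\tau\phi-i\xi\cdot x}\big(\nabla v-\sigma v\,(\nu,1)\big)=\nabla V+O(\tau b)V,\qquad
e^{\tau\phi-i\xi\cdot x}X_\nu v=X_\nu V+O(\tau b)V,
\]
and $\|\nabla V\|_{L^2}\le C\|X_\nu V\|_{L^2}$ by Plancherel's theorem.
\qed\end{demo}

\section{Roots of polynomial families}\label{poly}

A \emph{polynomial family} is a polynomial $T(x;z)$ in $x\in\R^2$ and $z\in\C$ which is monic in $z$. We write $T(x)=T(x;\cdot)$. The constants in this section depend only on $n$ and on bounds for the degrees and complexities involved.

\begin{lemma}\label{grad}
For each polynomial family $T$ there is a curve $Z$ of bounded complexity, outside of which the roots $\lambda_j$ of $T$ are locally analytic, with the following properties. Let $0<d\le\dist(y,Z)$.
\begin{enumerate}
\item $|\nabla(\lambda_i-\lambda_j)(y)|\le Cd^{-1}|(\lambda_i-\lambda_j)(y)|$ for all $i,j$.
\item Let $F$ be a polynomial family of degree at most $n$ in $z$ which divides $T$. If $d\le h$ and $\dd(F(x),F(y))\le A$ for $|x-y|\le h$, then each root $\lambda$ of $F$ satisfies
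\[
|\nabla\lambda(y)|\le C\frac Ah\Big(\frac hd\Big)^{1-1/n}.
\]
\end{enumerate}
\end{lemma}

\begin{demo}{Proof}
Let $J(x)$ be the last subdiscriminant of $T(x)$ which does not vanish identically, cf.\ \cite[2.1]{Rainer}. On $\{x\in\C^2:J(x)\ne0\}$ the number of distinct roots is constant, so the roots are locally holomorphic there, by \ref{split}. Let $Z$ be the closure of the union of
\[
\{(\operatorname{Re}w,x_2):w\in\C,\ x_2\in\R,\ J(w,x_2)=0\}
\]
and the analogous set with the variables interchanged. All but finitely many horizontal lines meet the displayed set in a finite set. So $Z$ is a curve, and it has bounded complexity.

By symmetry it suffices to estimate $\p_1$. The roots $\lambda_j(w,y_2)$ extend holomorphically to the complex disc $|w-y_1|<d$.

(1) On this disc $g=\lambda_i-\lambda_j$ vanishes either everywhere or nowhere. We may assume that $g$ is not constant. Its graph lies in the zero set of an irreducible factor of $\prod_{k,l}(v-\lambda_k+\lambda_l)\in\C[w,v]$. Hence $g$ takes each value at most $q$ times, with $q$ bounded. So the image of $\log g$ contains no disc of radius greater than $\pi q$. By Bloch's theorem it contains a disc of radius $cd\,|g'(y_1)/g(y_1)|$. This gives (1).

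(2) By lemma \ref{dist}, $|F(x;z)|\le[F(y)]_A(z)$ for real $x$ with $|x-y|\le h$. For fixed $z$ the left side is the modulus of a polynomial in $x$ of bounded degree. So, for complex $x$ with $|x-y|\le d$,
\[
|F(x;z)-F(y;z)|\le C\frac dh[F(y)]_A(z)\le C[F(y)]_{A'}(z),\qquad A'=A\Big(\frac dh\Big)^{1/n}.
\]
Thus $\dd(F(x),F(y))\le CA'$, again by lemma \ref{dist}. By connectedness $|\lambda(w,y_2)-\lambda(y)|\le CA'$ on the disc, and Cauchy's inequality gives (2).
\qed\end{demo}

\begin{lemma}\label{path}
Let $T$ be a polynomial family and $Z_1,\dots,Z_k$ curves of bounded complexity. Suppose that in $B(y,s)$, outside of a curve, the roots of $T$ are locally analytic with gradients bounded by
\[
g=a_0+\sum_{i=1}^k a_i\dist(\cdot,Z_i)^{-\gamma},\qquad a_i\ge0 .
\]
Then, for $|x-y|\le s$ and with $C$ independent of $k$,
\[
\dd(T(x),T(y))\le Cs\Big(a_0+\sum_{i=1}^k a_i(\dist(y,Z_i)+s)^{-\gamma}\Big).
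\]
\end{lemma}

\begin{demo}{Proof}
For almost every $\xi\in B(y,s)$ the broken line from $x$ through $\xi$ to $y$ meets the exceptional curve in a finite set. Since the roots are continuous, $\dd(T(x),T(y))$ is at most the integral of $g$ along this line. Averaging over $\xi$ in polar coordinates gives
\[
\dd(T(x),T(y))\le C\int_{B(y,s)}g(\xi)\big(|\xi-x|^{-1}+|\xi-y|^{-1}\big)\,d\xi .
\]
If $\dist(y,Z_i)\ge2s$, the $i$th term of $g$ is essentially constant on $B(y,s)$. Otherwise it contributes at most $Ca_is^{1-\gamma}$, by \eqref{int} applied to dyadic discs around $x$ and $y$.
\qed\end{demo}

\section{A subharmonic majorant for the roots}\label{major}

From now on the constants may also depend on $\Sigma$.

\begin{lemma}\label{graph}
There is $\varepsilon>0$ such that for each $\varepsilon$-graph $\Gamma$, with $d_\Gamma=\dist(\cdot,\Gamma)$, there exists a real function $\psi_\Gamma\in C^1(\R^2)$ satisfying
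\[
\Delta_\nu\psi_\Gamma\ge d_\Gamma^{-\gamma},\qquad |\psi_\Gamma|\le Cd_\Gamma^{2-\gamma},\qquad |\nabla\psi_\Gamma|\le Cd_\Gamma^{1-\gamma},
\]
and $|\nabla\psi_\Gamma(x)-\nabla\psi_\Gamma(y)|\le Cs(d_\Gamma(y)+s)^{-\gamma}$ for $|x-y|\le s$.
\end{lemma}

\begin{demo}{Proof}
Choose orthonormal coordinates in which $\Gamma=\{x_2=g(x_1)\}$. Let $(\chi_i)$ be a Whitney partition of unity on $\R^2\setminus\Gamma$, and let $t_i$ be the first coordinate of the center of the $i$th Whitney square. The function $\tilde g=\sum\chi_i\,g(t_i)$ satisfies
\[
|\tilde g(x)-g(x_1)|\le C\varepsilon d_\Gamma,\qquad |\nabla\tilde g|\le C\varepsilon,\qquad |\nabla^2\tilde g|\le C\varepsilon d_\Gamma^{-1}.
\]
Let $G=x_2-\tilde g$. For small $\varepsilon$ we have $|G|\approx d_\Gamma$ and $|\nabla G|\approx1$, and outside of $\Gamma$
\[
\Delta_\nu|G|^{2-\gamma}\ge c|G|^{-\gamma}|\nabla G|^2-C\varepsilon d_\Gamma^{-\gamma}\ge cd_\Gamma^{-\gamma}.
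\]
Let $\psi_\Gamma$ be a large constant multiple of $|G|^{2-\gamma}$, extended by zero on $\Gamma$. Then $|\nabla^j\psi_\Gamma|\le Cd_\Gamma^{2-\gamma-j}$ for $j\le2$. As $\gamma<1$, the gradient is continuous, and it is absolutely continuous on all lines which make an angle of at least $\pi/4$ with the $x_1$-axis. So the pointwise Hessian is the distributional one. The last estimate follows from the bound with $j=1$ if $d_\Gamma(y)\le2s$, and from the bound with $j=2$ otherwise.
\qed\end{demo}

\begin{lemma}\label{layer}
Consider a grid of closed squares $S$ of side $h$ with centers $c_S$, and for each $S$ a curve $Z_S$ of bounded complexity. Let $W$ be a positive continuous function with $W(x)\le C_0W(y)$ for $|x-y|\le h$. Then there are a real function $\psi\in C^1(\R^2)$ and a continuous function $\omega:\R^2\times(0,\infty)\to[0,\infty)$ such that:
\begin{enumerate}
\item $\omega(x,s)$ decreases and $s^\gamma\omega(x,s)$ increases with $s$, and $\omega(x,s)\le CW(x)(h/s)^\gamma$.
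\item $|\psi|+h|\nabla\psi|\le Ch^2W$, and $\Delta_\nu\psi\ge\omega(\cdot,s)-CW$ for all $s$.
\item If $|x-y|\le s\le h$, then
\[
\omega(x,s)+s^{-1}|\nabla\psi(x)-\nabla\psi(y)|\le C(\omega(y,s)+W(y)).
\]
For constant $W$ the restriction $s\le h$ can be dropped.
\item If $y\in S$, then $W(y)h^\gamma(\dist(y,Z_S)+s)^{-\gamma}\le C(\omega(y,s)+W(y))$.
\end{enumerate}
Here $C$ depends on $C_0$ and the complexity bound, but not otherwise on $h$ or $W$.
\end{lemma}

\begin{demo}{Proof}
Cover $Z_S\cap B(c_S,2h)$ by a bounded number of $\varepsilon$-graphs $\Gamma$, each of which meets $B(c_S,2h)$. Let $0\le\chi_S\le1$ be equal to $1$ on $S$ and supported in $B(c_S,h)$, with $|\nabla^j\chi_S|\le Ch^{-j}$ for $j\le 2$. Summing over the squares and their graphs, set
\[
\psi=h^\gamma\sum_{S,\Gamma}W(c_S)\chi_S\psi_\Gamma,\qquad
\omega(x,s)=h^\gamma\sum_{S,\Gamma}W(c_S)\chi_S(x)(d_\Gamma(x)+s)^{-\gamma}.
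\]
On a disc of radius $h$ with center $y$ only a bounded number of terms is present, and for these $W(c_S)\approx W(y)$ and $d_\Gamma\le Ch$. Now (1) is clear. In (2) the terms in which $\chi_S$ is differentiated contribute $O(W)$, by lemma \ref{graph}.

For (3) use lemma \ref{graph}, the relation $d_\Gamma(x)+s\approx d_\Gamma(y)+s$, and $|\chi_S(x)-\chi_S(y)|\le Cs/h$. The terms containing a difference or a derivative of $\chi_S$ again contribute $O(W)$, because $(s/h)(h/s)^\gamma\le1$. If $W$ is constant and $s>h$, then (3) follows from (1) and (2). Finally, (4) is trivial if $\dist(y,Z_S)\ge h$. Otherwise a nearest point of $Z_S$ lies on one of the graphs.
\qed\end{demo}

\begin{proposition}\label{coarse}
Let $F(x;z)$ be monic of degree at most $n$ in $z$, with coefficients of finite norm in $C^{n,1}(\R^2)$. Then there are a real function $\psi\in C^1(\R^2)$ and a continuous function $\omega:\R^2\times(0,1]\to[1,\infty)$ such that:
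\begin{enumerate}
\item $\omega(x,s)$ decreases and $s^\gamma\omega(x,s)$ increases with $s$, and $\omega(x,s)\le Cs^{-\gamma}$.
\item $\Delta_\nu\psi\ge\omega(\cdot,s)$ for all $s$.
\item If $|x-y|\le s$, then $\omega(x,s)\le C\omega(y,s)$ and
\[
|\nabla\psi(x)-\nabla\psi(y)|+\dd(F(x),F(y))\le Cs\,\omega(y,s).
\]
\end{enumerate}
\end{proposition}

\begin{demo}{Proof}
Let $S$ be a dyadic square of side $h=h_j=2^{-j}$, $j\ge0$. Let $T_S$ arise from $F$ by replacing the coefficients by their Taylor polynomials of degree $n$ at $c_S$. By \eqref{ostr},
\begin{equation}\label{taylor}
\dd(T_S(x),F(x))\le Ch^{1+1/n},\qquad x\in B(c_S,2h).
\end{equation}
For $j\ge1$ let $S'$ be the parent of $S$; then $B(c_S,2h)\subseteq B(c_{S'},4h)$. For $j=0$ put $T_{S'}=z^{\deg F}$. Let $Z_S$ be the curve which lemma \ref{grad} associates with the product $T_ST_{S'}$. Let $g_S$ and $g_{S'}$ be the largest length of the gradient of a root of $T_S$ and $T_{S'}$, respectively.

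Consider a point of $B(c_S,2h)\setminus Z_S$, and let $d$ be the minimum of $h$ and its distance to $Z_S$. Each root of $T_S$ is within $Ch^{1+1/n}$ of a root of $T_{S'}$, so \ref{grad}(1) gives $g_S\le g_{S'}+Ch^{1+1/n}d^{-1}$. The roots of $T_S$ are uniformly bounded on $B(c_S,3)$, so \ref{grad}(2), on the scale $1$, gives $g_S\le Cd^{1/n-1}$. Put $\kappa=1/(2n)$. The geometric mean with weights $1-\kappa$ and $\kappa$ yields
\[
g_S\le g_{S'}+C\min\{h^{1+1/n}d^{-1},d^{1/n-1}\}\le g_{S'}+Ch^\kappa(h/d)^\gamma .
\]
Iterating along the ancestors $S=S_j\subseteq\cdots\subseteq S_0$, we find
\begin{equation}\label{tele}
g_S\le C+C\sum_{i=0}^jh_i^{\kappa+\gamma}\dist(\cdot,Z_{S_i})^{-\gamma}\qquad\text{in }B(c_S,2h),
\end{equation}
outside of the curves $Z_{S_i}$.

Apply lemma \ref{layer} to the grid of side $h_i$, with the constant $W=h_i^\kappa$, and call the result $(\psi_i,\omega_i)$. Since $\sum h_i^\kappa<\infty$, the functions
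\[
\psi=C_1|x|^2+\sum_{i\ge0}\psi_i,\qquad\omega=1+\sum_{i\ge0}\omega_i,
\]
with $C_1$ large, have all required properties, except possibly the bound for $\dd$. To prove that bound choose $j$ with $h_j/2<s\le h_j$ and a square $S$ of side $h_j$ containing $y$. By \eqref{taylor}, \eqref{tele}, lemma \ref{path}, and \ref{layer}(4),
\[
\dd(F(x),F(y))\le Cs\Big(1+\sum_{i=0}^jh_i^{\kappa+\gamma}(\dist(y,Z_{S_i})+s)^{-\gamma}\Big)\le Cs\,\omega(y,s).\qed
\]
\end{demo}

\section{Construction of the weight}\label{weight}

\subsection{The setting}\label{setting}
Let $P_m$ be elliptic near $0\in\R^2$, with $C^{n,1}$ coefficients and characteristic roots of multiplicity at most $n$. We consider two cases:
\begin{enumerate}
\item[(a)] $n=3$ and $L=P_m+P_{m-1}$, where $P_{m-1}$ has Lipschitz coefficients;
\item[(b)] $n$ is arbitrary and $L=P_m$; here we put $p_{m-1}=0$.
\end{enumerate}
We may assume that $p_m$ is monic. By \ref{split}, $p_m$ is near $0$ a product of monic factors $Q$ with $C^{n,1}$ coefficients, one for each distinct root of $p_m(0;\cdot)$. Let $\Sigma$ be a union of disjoint closed discs in $\C\setminus\R$ centered at these roots. For $x$ near $0$ the roots of each factor lie in the corresponding disc of half the radius. We extend the coefficients of the factors from a neighborhood of $0$ to functions of finite norm in $C^{n,1}(\R^2)$.

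Fix a unit vector $\theta$ and put
\[
\Phi(x)=x\cdot\theta+a(x\cdot\theta)^2-(x\cdot\theta^\perp)^2,\qquad \ell=\frac1{16a},\qquad\eta=\frac{\ell^2}{32},
\]
where $a\ge1$ is so large that $\Delta_\nu\Phi\ge1$. Then $|\nabla\Phi-\theta|\le1/4$ on $B(0,2\ell)$.

We call a factor $Q$ \emph{critical} if we are in case (a) and $\deg Q=3$. For a critical factor let $\mu(x)$ be the mean of its roots, let $R=p_m/Q$, and set
\[
b(x,z,\zeta)=\frac{p_{m-1}(x;z)}{R(x;z)\,\sigma(z,\zeta)},\qquad\beta(x,\zeta)=b(x,\mu(x),\zeta).
\]
The function $b$ is Lipschitz for $x$ near $0$, $z$ in the disc belonging to $Q$, and $|\zeta-\theta|\le1/2$. We extend $\beta$ from this range to a bounded Lipschitz function on $\R^2\times\R^2$.

There will be three large parameters $K\le\Lambda\le\tau$, chosen in this order. \emph{The constants $C,c$ depend on none of them.} We put
\[
\rho=\frac1{K\Lambda},\qquad\phi_0(x)=\rho\,\Phi(x/\rho),\qquad D=B(0,\rho\ell),\qquad 2D=B(0,2\rho\ell).
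\]
Given a weight $\phi$, the \emph{modified factors} are
\[
\hat Q(x;z)=Q(x;z)+\tau^{-1}\beta(x,\nabla\phi(x))\quad\text{if $Q$ is critical},\qquad\hat Q=Q\quad\text{otherwise}.
\]

\begin{proposition}\label{fine}
Let $K\ge1$. If $\Lambda$ is large in terms of $K$, and $\tau$ is large in terms of $\Lambda$, there are a real function $\phi\in C^1(\R^2)$ and a function $r:\R^2\to(0,(\Lambda\tau)^{-1/2}]$ with the following properties, where $\delta=1/(\tau r)$.
\begin{enumerate}
\item $|\nabla\phi-\nabla\phi_0|\le\eta$ and $|\phi-\phi_0|\le\eta\rho$ on $2D$.
\item $\sup\delta\to0$ as $\tau\to\infty$, and $r(x)\approx r(y)$ for $|x-y|\le r(y)$.
\item On $B(y,r(y))$ we have $\Delta_\nu\phi\ge cK\tau^{-1}r(y)^{-2}$ and $|\nabla\phi-\nabla\phi(y)|\le CK\delta(y)$.
\item $\dd(\hat Q(x),\hat Q(y))\le C\delta(y)$ for $|x-y|\le r(y)$ and each factor $Q$.
\end{enumerate}
\end{proposition}

The bound for $r$ implies
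\begin{equation}\label{delta}
\delta^2\ge\Lambda/\tau\ge K/\tau,\qquad\delta\ge r .
\end{equation}

\begin{demo}{Proof}
\emph{Step 1: The uncorrected weight.} Apply proposition \ref{coarse} to each factor, and let $\psi$ and $\omega$ be the sums of the resulting functions. After subtracting an affine function we have $\psi(0)=0$ and $|\nabla\psi(x)|\le C|x|^{1-\gamma}$ for $|x|\le1$. Put
\[
\phi_1=\phi_0+K\psi,\qquad w_1(x,s)=\Lambda+\omega(x,s).
\]
Since $\Delta_\nu\phi_0\ge K\Lambda$ and $|\nabla^2\phi_0|\le CK\Lambda$, we have
\begin{equation}\label{phi1}
\Delta_\nu\phi_1\ge Kw_1(\cdot,s),\qquad|\nabla\phi_1(x)-\nabla\phi_1(y)|\le CKs\,w_1(y,s)\quad(|x-y|\le s\le 1).
\end{equation}
On $2D$ we have $|\nabla\phi_1-\nabla\phi_0|\le CK\rho^{1-\gamma}$. So $\phi_1$ satisfies (1) with $\eta/2$ in place of $\eta$ if $\Lambda$ is large.

\emph{Step 2: The correction.} Let
\[
h=\tau^{-1/3},\qquad W(x)=w_1(x,h).
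\]
Then $W\ge\Lambda\ge K$, and $hW\le\Lambda h+Ch^{1-\gamma}$ tends to $0$ uniformly as $\tau\to\infty$. We center each critical factor,
\[
F(x;z)=Q(x;z+\mu(x))=z^3+f_2(x)z+f_3(x).
\]
For a square $S$ of the grid of side $h$ let $f_{i,S}$ be the Taylor polynomial of $f_i$ of degree $3$ at $c_S$, and define the polynomial family
\[
T_S(x;z)=z^3+f_{2,S}(x)z+f_{3,S}(x)+\tau^{-1}\beta(c_S,\nabla\phi_1(c_S)).
\]
Let $Z_S$ be the union, over the critical factors, of the curves which lemma \ref{grad} associates with these families. If there is no critical factor, $Z_S$ is empty. Lemma \ref{layer} provides $(\psi_*,\omega_*)$. We set
\[
\phi=\phi_1+c_0K\psi_*,\qquad w(x,s)=w_1(x,s)+\omega_*(x,s)\quad(0<s\le h),
\]
where $c_0\in(0,1]$ is so small that $c_0C\le1/2$ for the constant in \ref{layer}(2). Since $W\le w_1(\cdot,s)$ for $s\le h$, lemma \ref{layer} and \eqref{phi1} give, for $|x-y|\le s\le h$,
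\begin{equation}\label{phi}
\Delta_\nu\phi\ge cKw(\cdot,s),\quad w(x,s)\approx w(y,s),\quad|\nabla\phi(x)-\nabla\phi(y)|\le CKs\,w(y,s).
\end{equation}
Moreover $|\phi-\phi_1|+|\nabla\phi-\nabla\phi_1|\le CKhW$. This proves (1) for large $\tau$.

\emph{Step 3: The scale.} The function $s\mapsto s\,w(y,s)$ is increasing, and $w\ge\Lambda$. So there is a unique $r=r(y)$ in $(0,(\Lambda\tau)^{-1/2}]$ with
\[
\tau r^2w(y,r)=1 .
\]
Writing $w=w(y,r)$ we have $\delta=rw$ and $\delta^2=w/\tau$. In particular, $\delta\le h\,w(y,h)\le ChW(y)$ tends to $0$ uniformly. If $|x-y|\le r(y)$, then $\tau r(y)^2w(x,r(y))\approx1$ by \eqref{phi}, and monotonicity gives $r(x)\approx r(y)$. So (2) holds, and (3) follows from \eqref{phi}. For noncritical factors (4) follows from \ref{coarse}(3).

\emph{Step 4: Reduction of (4) to a polynomial family.} Let $Q$ be critical, $y\in S$, and $|x-y|\le r=r(y)$. We abbreviate $\delta=\delta(y)$, $W=W(y)$, and $T=T_S$. Since $\mu$ is Lipschitz and $r\le\delta$, it suffices to prove (4) for
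\[
\hat F(x;z)=\hat Q(x;z+\mu(x))=T(x;z)+(f_2-f_{2,S})(x)\,z+t(x),
\]
where
\[
t(x)=(f_3-f_{3,S})(x)+\tau^{-1}\big(\beta(x,\nabla\phi(x))-\beta(c_S,\nabla\phi_1(c_S))\big).
\]
On $B(c_S,3h)$ the Taylor remainders are $O(h^4)=O(h/\tau)$, and their gradients are $O(h^3)=O(1/\tau)$. Using \eqref{phi1}, the bound for $\nabla\phi-\nabla\phi_1$, (3), and \eqref{delta}, we get
\[
|t(y)|\le CKhW/\tau,\qquad|t(x)-t(y)|\le CK\delta/\tau\le C\delta^3 .
\]
Put $t=t(y)$. By \eqref{lin} and \eqref{const}, $\dd(\hat F(x),T(x)+t)\le C\delta$, and likewise at $y$. It remains to show that
\begin{equation}\label{goal}
\dd(T(x)+t,T(y)+t)\le C\delta .
\end{equation}

Let $d=\min\{\dist(y,Z_S),h\}$. By \ref{layer}(4) and $w\ge W$,
\begin{equation}\label{wlow}
w\ge cW\Big(\frac h{d+r}\Big)^\gamma .
\end{equation}
As $2\gamma\ge1$, $d+r\le 2h$, and $W\ge K$, it follows that $w^2\ge cKhW/(d+r)$. Since $w^2/\tau=\delta^3/r$, we obtain
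\begin{equation}\label{tsmall}
|t|\le C\delta^3\,\frac{d+r}r .
\end{equation}

On $B(c_S,3h)$ the roots of $T$ are within $C\tau^{-1/3}=Ch$ of those of $F$, by \eqref{ostr}. The latter vary there by at most $ChW$, by \ref{coarse}(3). So \ref{grad}(2) shows that the roots $\lambda_j$ of $T$ satisfy
\begin{equation}\label{gradT}
|\nabla\lambda_j|\le CW\big(1+h^\gamma\dist(\cdot,Z_S)^{-\gamma}\big)\qquad\text{in }B(y,r)\setminus Z_S .
\end{equation}
By lemma \ref{path} and \eqref{wlow}, $\dd(T(x),T(y))\le Crw=C\delta$.

\emph{Step 5: Proof of \eqref{goal}.} Let $C_1\ge2$ be a large constant. If $d\le C_1r$, then $|t|\le C\delta^3$ by \eqref{tsmall}, and \eqref{goal} follows from \eqref{const} and the last estimate of step 4.

Let $d>C_1r$. Then the $\lambda_j$ are analytic near the closure of $B(y,r)$, and $|\lambda_j(x)-\lambda_j(y)|\le C\delta$ by \eqref{gradT} and \eqref{wlow}. By \ref{grad}(1),
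\[
(\lambda_i-\lambda_j)(y)=(\lambda_i-\lambda_j)(x)\,(1+O(r/d)).
\]
Given $z\in\C$, choose $i$ so that $|z-\lambda_i(x)|$ is minimal, and put $z'=z+\lambda_i(y)-\lambda_i(x)$. Then $|z'-z|\le C\delta$. Since $|(\lambda_i-\lambda_j)(x)|\le2|z-\lambda_j(x)|$, we have for all $j$
\[
z'-\lambda_j(y)=(z-\lambda_j(x))(1+O(r/d)).
\]
The constants in these $O$-terms do not depend on $C_1$. So for large $C_1$ we obtain $T(x;z)=T(y;z')(1+O(r/d))$. With \eqref{tsmall} this gives
\[
|T(x;z)+t|\le C|T(y;z')+t|+C\frac rd|t|\le C\,[T(y)+t]_\delta(z).
\]
Now \eqref{goal} follows from lemma \ref{dist}(3).
\qed\end{demo}

\section{The Carleman estimate}\label{Carl}

\begin{proposition}\label{carleman}
In the setting of \ref{setting} there are constants $K$ and $C$ with the following property. If $\Lambda$ is large, $\tau$ is large in terms of $\Lambda$, and $\phi$ is the weight of proposition \ref{fine}, then
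\[
\Lambda^n\sum_{|\alpha|<m}\tau^{2(m-|\alpha|)-n}\|e^{\tau\phi}\p^\alpha u\|_{L^2}^2\le C\|e^{\tau\phi}Lu\|_{L^2}^2
\]
for all $u\in H^m(\R^2)$ with compact support in $D$.
\end{proposition}

\begin{demo}{Proof}
We write $\|\cdot\|_B$ for the weighted norm of \ref{first} taken over $B$. Note that $|\nabla\phi-\theta|\le1/2$ on $2D$. We take $\tau$ so large that $K\delta\le1$ and $B(y,r(y))\subseteq2D$ for $y\in\overline D$.

\emph{Step 1: Freezing the coefficients.} Fix $y\in\overline D$ and write $r=r(y)$, $\delta=\delta(y)$, $B=B(y,r)$. Apply lemma \ref{dist}(1) to each modified factor at $y$. This gives points $\nu_1,\dots,\nu_m$, at mutual distance at least $\delta$ and within $C\delta$ of the roots of the modified factors. For large $\tau$ each $\nu_j$ lies in the disc of $\Sigma$ belonging to its factor. Put
\[
Y_j=\prod_{i\ne j}X_{\nu_i},\qquad\Pi=X_{\nu_j}Y_j,\qquad\pi_j=\prod_{i\ne j}(\nu_j-\nu_i).
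\]
If $\nu_j$ belongs to the factor $Q$, then $|\pi_j|\ge c\delta^{\deg Q-1}$. Moreover, by \ref{fine}(4),
\begin{equation}\label{hatQ}
|\hat Q(x;\nu_j)|\le C\delta|\pi_j|,\qquad x\in B .
\end{equation}
By Lagrange's formula, a homogeneous operator of order $m-1$ with associated polynomial $q(z)$ equals $\sum_jq(\nu_j)\pi_j^{-1}Y_j$. Since $P_m-\Pi$ is divisible by $\p_2$, we get
\begin{equation}\label{lagr}
Lu=\Pi u+\sum_{j=1}^m\pi_j^{-1}\big(p_m(x;\nu_j)\p_2+p_{m-1}(x;\nu_j)\big)Y_ju .
\end{equation}
Define
\[
E=\sum_{j=1}^m\big(|Y_ju|+\tau^{-1}|\nabla Y_ju|\big).
\]
Lagrange's formula and \eqref{delta} also give
\begin{equation}\label{low}
|\nabla^{m-1}u|\le C\delta^{1-n}E\le C(\tau/\Lambda)^{(n-1)/2}E .
\end{equation}

\emph{Step 2: The terms of the sum in \eqref{lagr}.} Suppose that $\nu_j$ belongs to a noncritical factor. Then $|p_m(x;\nu_j)/\pi_j|\le C\delta=C/(\tau r)$ on $B$, by \eqref{hatQ}. Either $p_{m-1}=0$, or the factor has degree at most $2$ and $|\pi_j|\ge c\delta\ge cr$. So the $j$th term is $O(E/r)$.

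Suppose that $\nu_j$ belongs to a critical factor $Q$. Put $\sigma_j=\tau\sigma(\nu_j,\nabla\phi(y))$, so that $|\sigma_j|\approx\tau$. We write
\[
p_m\p_2+p_{m-1}=\Big(p_m+\frac{p_{m-1}}{\sigma_j}\Big)\p_2-\frac{p_{m-1}}{\sigma_j}(\p_2-\sigma_j),
\]
with the polynomials evaluated at $(x;\nu_j)$. The first coefficient equals
\[
R(x;\nu_j)\big(Q(x;\nu_j)+\tau^{-1}b(x,\nu_j,\nabla\phi(y))\big).
\]
By \ref{fine}(3), the expression in parentheses differs from $\hat Q(x;\nu_j)$ by at most
\[
C\tau^{-1}\big(|\nu_j-\mu(x)|+K\delta\big).
\]
Let $\varsigma\ge\delta$ be the larger of the distances from $\nu_j$ to the two other points belonging to $Q$. Then $|\pi_j|\ge c\delta\varsigma$. Also $|\nu_j-\mu(x)|\le C\varsigma$, because $\mu(x)$ is the mean of the roots of $\hat Q(x)$. By \eqref{delta}, the difference is thus at most $C\delta^2\varsigma\le C\delta|\pi_j|$. Together with \eqref{hatQ} this shows that the first coefficient is $O(\delta|\pi_j|)$. For the second one,
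\[
\Big|\frac{p_{m-1}}{\sigma_j\pi_j}\Big|\le\frac C{\tau\delta^2}\le\frac C\Lambda .
\]
Altogether we have on $B$
\begin{equation}\label{Pi}
|\Pi u|\le|Lu|+\frac CrE+\frac C\Lambda\sum_{j\text{ critical}}|(\p_2-\sigma_j)Y_ju| .
\end{equation}

\emph{Step 3: The local estimate.} Let $\chi\in C_c^\infty(B)$ be equal to $1$ on $B'=B(y,r/2)$, with $0\le\chi\le1$ and $|\nabla\chi|\le C/r$. Put $v_j=\chi Y_ju$. By lemma \ref{first} and \ref{fine}(3),
\[
\|v_j\|\le CK^{-1/2}r\|X_{\nu_j}v_j\|,\qquad\|\nabla v_j-\sigma_jv_j\,(\nu_j,1)\|\le CK^{1/2}\|X_{\nu_j}v_j\|,
\]
where $\sigma_j$ is now defined as above for all $j$. As $K^{1/2}\tau^{-1}=K^{1/2}\delta r\le K^{-1/2}r$, it follows that
\[
K^{1/2}\|E\|_{B'}\le Cr\mathcal X,\qquad\text{where}\quad\mathcal X=\sum_j\|X_{\nu_j}v_j\| .
\]
On the other hand, $X_{\nu_j}v_j=\chi\Pi u+O(E/r)$ and $\chi(\p_2-\sigma_j)Y_ju=(\p_2-\sigma_j)v_j+O(E/r)$. So \eqref{Pi} gives
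\[
\mathcal X\le C\|Lu\|_B+Cr^{-1}\|E\|_B+CK^{1/2}\Lambda^{-1}\mathcal X .
\]
For large $\Lambda$ the last term is absorbed. We conclude that
\begin{equation}\label{local}
K\|E\|_{B'}^2\le\frac C{\Lambda\tau}\|Lu\|_B^2+C\|E\|_B^2 .
\end{equation}

\emph{Step 4: Summation.} By Vitali's covering lemma there are finitely many points $y_k\in\overline D$ such that the discs $B(y_k,r(y_k)/10)$ are disjoint and the discs $B_k'=B(y_k,r(y_k)/2)$ cover $\overline D$. Let $B_k$, $\nu_j^k$, $\pi_j^k$, $Y_j^k$, $E_k$ be the objects attached to $y_k$. If $B_k$ and $B_l$ have a common point, then $r(y_k)\approx r(y_l)$ by \ref{fine}(2). Hence the $B_k$ have bounded overlap. In the same situation \ref{fine}(4) gives $|\nu_j^k-\nu_j^l|\le C\delta(y_l)$ after relabeling. In Lagrange's formula
\[
Y_j^k=\sum_i\frac{\prod_{q\ne j}(\nu_i^l-\nu_q^k)}{\pi_i^l}\,Y_i^l
\]
the coefficients are therefore bounded, since the $\nu_i^l$ are $\delta(y_l)$-separated. Thus $E_k\le CE_l$. As all $E_k$ vanish outside of $D$, we obtain
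\[
\sum_k\|E_k\|_{B_k}^2\le C\sum_l\|E_l\|_{B_l'}^2 .
\]
Now sum \eqref{local} over $k$ and fix $K$ so large that the last term is absorbed. With \eqref{low} we get
\[
\Lambda^n\tau^{2-n}\|\nabla^{m-1}u\|^2\le C\|Lu\|^2 .
\]
Finally, $\theta\cdot\nabla\phi\ge1/2$ on $D$. Integration by parts gives $\tau\|v\|\le2\|\nabla v\|$ for $v\in H^1$ with compact support in $D$. This yields the terms of lower order.
\qed\end{demo}

\section{Unique continuation}\label{UC}

\begin{theorem}\label{main}
Let $\Omega\subseteq\R^2$ be open and connected. Let $P_m$ be elliptic on $\Omega$, with coefficients in $C^{n,1}_{\mathrm{loc}}(\Omega)$ and characteristic roots of multiplicity at most $n$ at each point. Let $L=P_m$ or, if $n=3$, let $L=P_m+P_{m-1}$, where $P_{m-1}$ has locally Lipschitz coefficients. Let $M\ge0$, let $U\subseteq\Omega$ be open and nonempty, and let $\Omega'\Subset\Omega$ be open. Then there are $C>0$ and $\vartheta\in(0,1]$ such that every $u\in H^m(\Omega)$ with
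\begin{equation}\label{ineq}
|Lu|\le M\sum_{|\alpha|\le m-n/2}|\p^\alpha u|\qquad\text{a.e.\ in }\Omega
\end{equation}
satisfies
\[
\|u\|_{H^{m-1}(\Omega')}\le C\|u\|_{H^{m-1}(U)}^\vartheta\|u\|_{H^{m-1}(\Omega)}^{1-\vartheta}.
\]
\end{theorem}

\begin{demo}{Proof}
Write $N(A)$ for the $H^{m-1}$ norm of $u$ over a set $A$. It is enough to consider solutions of \eqref{ineq} with $N(\Omega)\le1$. Call a point \emph{good} if it has a neighborhood $V$ such that $N(V)\le CN(U)^\vartheta$ for all these solutions and some $C,\vartheta>0$. The good points form an open set which contains $U$, and an estimate of the same form holds on each of its compact subsets. We must show that all points are good.

If not, there is an open disc $D'$ of good points with a boundary point in $\Omega$ which is not good. We take that point as the origin and use the notation of \ref{setting}, with $\theta$ the inner unit normal of $D'$ at $0$. If $x\cdot\theta\le0$ and $|x|\le\ell$, then $\Phi(x)\le-|x|^2$. So
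\[
G=\{x:\ell/2\le|x|\le\ell,\ \Phi(x)\ge-4\eta\}
\]
is a compact subset of the half plane $x\cdot\theta>0$. Fix $\Lambda$ so large that proposition \ref{carleman} applies, that $\rho G\subseteq D'$, and that $\Lambda^n$ is a large multiple of $M^2$.

Let $\chi\in C_c^\infty(D)$ be equal to $1$ on $B(0,\rho\ell/2)$, and let $A=D\setminus B(0,\rho\ell/2)$. From here on $C'$ denotes constants which are independent of $\tau$ and $u$. By \eqref{ineq},
\[
|L(\chi u)|\le M\sum_{|\alpha|\le m-n/2}|\p^\alpha(\chi u)|+C'\,\mathbf 1_A\sum_{|\alpha|<m}|\p^\alpha u| .
\]
In proposition \ref{carleman} the derivatives with $|\alpha|\le m-n/2$ carry nonnegative powers of $\tau$. So the first sum is absorbed, by the choice of $\Lambda$.

By \ref{fine}(1), $\phi\le-3\eta\rho$ on $A\setminus\rho G$, $\phi\le\rho$ on $D$, and $\phi\ge-2\eta\rho$ on $V=B(0,\eta\rho/2)$. Hence, for all large $\tau$,
\[
N(V)\le C'\tau^{n/2}\big(e^{2\rho\tau}N(\rho G)+e^{-\eta\rho\tau}\big).
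\]
If $N(\rho G)=0$ we let $\tau\to\infty$. If $N(\rho G)$ is small and positive we choose $\tau$ so that the two terms in parentheses are equal. Otherwise we use $N(V)\le1$. In all cases $N(V)\le C'N(\rho G)^{\vartheta'}$ for some $\vartheta'>0$ independent of $u$. Since $\rho G$ is a compact set of good points, $0$ is good. This is a contradiction.
\qed\end{demo}

Exhausting $\Omega$ by relatively compact connected open sets, we obtain the two results announced in the introduction. Solutions are taken in $H^m_{\mathrm{loc}}(\Omega)$.

\begin{corollary}\label{triple}
Let $P$ be elliptic on a connected open set $\Omega\subseteq\R^2$, with characteristic roots of multiplicity at most three. Assume that the coefficients of $P_m$ are locally $C^{3,1}$, those of $P_{m-1}$ locally Lipschitz, and the others locally bounded. Then $P$ has the unique continuation property. \qed
\end{corollary}

The hypothesis on the roots is automatic if $m\le3$. It is also automatic if $m\le6$ and $P_m$ is real, since then the roots come in pairs of distinct conjugates.

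\begin{corollary}\label{any}
Let $P$ be elliptic on a connected open set $\Omega\subseteq\R^2$, with characteristic roots of multiplicity at most $n$. Assume that the coefficients of $P_m$ are locally $C^{n,1}$, and that $P-P_m$ has order at most $m-n/2$ and locally bounded coefficients. Then $P$ has the unique continuation property. In particular, this holds for every homogeneous elliptic operator $P=P_m$ with $C^{m,1}$ coefficients. \qed
\end{corollary}

\begin{remark}
In corollary \ref{triple} the bound on the multiplicity cannot be raised to four, even for $C^\infty$ coefficients \cite[Theorem 4]{Plis}. The Lipschitz condition on $P_{m-1}$ cannot be weakened to continuity, even if $P_m$ has constant coefficients \cite{Cohen}. The restriction to two variables is essential as well: \cite{Plis} contains a counterexample in three variables with a real operator of order four, whose roots are at most double.

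We do not claim that $C^{n,1}$ is the least possible regularity of the leading coefficients. The threshold for the absolute continuity of the roots of a polynomial of degree $n$ is $C^{n-1,1}$, by \cite{PR18}. We do not know whether $C^{2,1}$ suffices in corollary \ref{triple}.
\end{remark}

\end{document}
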